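\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\sep}{sep}

\begin{document}

\title[Analytic Liv\v{s}ic theorems on surfaces]{Analytic Liv\v{s}ic theorems for surface diffeomorphisms: existence and regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a real-analytic diffeomorphism of a closed surface, and let $A$ be a real-analytic cocycle of invertible operators on a Banach space with trivial periodic data. We prove that, for every non-atomic ergodic hyperbolic measure, the cohomological equation has a real-analytic solution on an invariant \emph{open} set of full measure. If $f$ is transitive and has positive entropy, one analytic solution is defined off a nowhere dense compact set of zero entropy. We also prove that every measurable solution with respect to an SRB measure is analytic on an open set of full measure. The existence theorem is false in the $C^\infty$ category.
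\end{abstract}

\maketitle

\section{Introduction}

Let $f:M\to M$ be a dynamical system and $G$ a topological group. A map $A:M\to G$ is a \emph{coboundary} when the \emph{cohomological equation}
\begin{equation}\label{coh}
A(x)=C(fx)C(x)^{-1}
\end{equation}
has a solution $C$. The equation can be solved along the orbit of a periodic point $p$ exactly when
\begin{equation}\label{per}
A(f^{n-1}p)\cdots A(fp)A(p)=\Id\qquad\text{whenever } f^np=p .
\end{equation}
Liv\v{s}ic \cite{L1,L2} discovered that for real-valued H\"older functions over a transitive hyperbolic system there is no other obstruction, and that measurable solutions are continuous. Three questions have guided later work.
\begin{enumerate}
\item Which groups $G$ can be allowed?
\item How much hyperbolicity does $f$ need?
\item How regular are the solutions?
\end{enumerate}
We recall some answers, arranged by the type of dynamics.

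$\bullet$ \emph{Uniformly hyperbolic systems.} Condition \eqref{per} is sufficient for matrix groups \cite{Kal}, Banach rings \cite{GG} and groups of diffeomorphisms \cite{AKL}. Measurable solutions are H\"older continuous for matrix cocycles \cite{Bu} and for Banach cocycles \cite{ZC}. Over Anosov systems, smooth data give smooth solutions \cite{LMM,Jo} and analytic data give analytic solutions \cite{dlL97}. Recent work treats pairs of cocycles \cite{KS,Sa} and the optimal modulus of continuity \cite{JZ}.

$\bullet$ \emph{Partially hyperbolic systems.} For accessible systems there is a parallel theory, with cycles of stable and unstable paths in place of periodic orbits \cite{KK,Wi}.

$\bullet$ \emph{Nonuniformly hyperbolic systems.} Given a hyperbolic measure, \eqref{per} yields a measurable solution. This is due to Katok and Mendoza \cite[Supplement]{KH} for $G=\mathbb R$, to Zou and Cao \cite{ZC0} and Backes and Poletti \cite{BaP} for matrices, and to Zou and Cao \cite{ZC} for the group $GL(X)$ of invertible bounded operators on a Banach space $X$. The known regularity theorems give H\"older continuity, or smoothness in the sense of Whitney, on Pesin sets or Cantor sets \cite{dlL92,Po,NT}. Such sets usually have empty interior. Stronger conclusions have been obtained for systems with special structure, such as Markov maps and maps with a neutral fixed point \cite{BHN,JZZ}.

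In this paper we answer the second and third questions for real-analytic surface diffeomorphisms and $G=GL(X)$. The solution, which Pesin theory provides only as a measurable map, turns out to be analytic on an open set. To our knowledge this is new even for $G=\mathbb R$.

\subsection{Existence of analytic solutions}
By a \emph{saddle} we mean a hyperbolic periodic point with one contracting and one expanding direction. Homoclinic relations are recalled in Subsection~\ref{ss:hyp}. Every non-atomic ergodic hyperbolic measure of a surface diffeomorphism is homoclinically related to the orbit of some saddle.

\begin{theorem}\label{thmA}
Let $f$ be a real-analytic diffeomorphism of a closed surface $M$, let $\Orb$ be the orbit of a saddle, and let $A:M\to GL(X)$ be real-analytic. Suppose that \eqref{per} holds at the saddles homoclinically related to $\Orb$. Then there are an $f$-invariant open set $U\subset M$ and a real-analytic map $C:U\to GL(X)$ such that
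\[
A(x)=C(fx)C(x)^{-1}\qquad\text{for every } x\in U,
\]
and $\mu(U)=1$ for every non-atomic ergodic hyperbolic measure $\mu$ homoclinically related to $\Orb$.
\end{theorem}

For an ergodic measure, two solutions differ almost everywhere by a constant factor on the right. So in this setting the measurable solution of \cite[Theorem 1.1]{ZC} has an analytic version. The set $U$ may contain tangencies, sinks and elliptic islands, about which nothing is assumed. The equation holds on those orbits too.

For transitive maps we obtain a Liv\v{s}ic theorem whose statement does not mention hyperbolicity.

\begin{corollary}\label{corA}
Let $f$ be a topologically transitive real-analytic diffeomorphism of a closed surface $M$ with positive topological entropy. Let $A:M\to GL(X)$ be real-analytic and satisfy \eqref{per} at all periodic points. Then there is a nowhere dense compact invariant set $Z$ with $h_{\mathrm{top}}(f|_Z)=0$ such that \eqref{coh} has a real-analytic solution on $M\setminus Z$.
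\end{corollary}

Analyticity cannot be replaced by smoothness in Theorem~\ref{thmA}, even if we ask only for a continuous solution.

\begin{proposition}\label{propC}
On every closed surface there are a $C^\infty$ diffeomorphism $f$, an ergodic measure $\mu$ of positive entropy, and a $C^\infty$ function $\phi$ whose sum over every periodic orbit is zero, such that $\phi=u\circ f-u$ has no continuous solution on any invariant open set of positive $\mu$-measure.
\end{proposition}

\subsection{Analytic regularity of measurable solutions}
An ergodic measure is an \emph{SRB measure} if it has a positive Lyapunov exponent and its conditional measures on unstable manifolds are absolutely continuous. As in \cite{ZC}, a map is \emph{$\mu$-continuous} if it is continuous on each of countably many compact sets whose union has full measure. When $\dim X<\infty$ this just means measurable.

\begin{theorem}\label{thmB}
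Let $f$ be a real-analytic diffeomorphism of a closed surface $M$ with an ergodic SRB measure $\mu$, and let $A:M\to GL(X)$ be real-analytic. Suppose that a $\mu$-continuous map $C:M\to GL(X)$ satisfies \eqref{coh} $\mu$-almost everywhere. Then $C$ agrees $\mu$-almost everywhere with a real-analytic solution of \eqref{coh} defined on an invariant open set of full $\mu$-measure.
\end{theorem}

This is the nonuniformly hyperbolic counterpart of the regularity theorem \cite[Theorem 1.2]{ZC}. Applied to the Jacobian, the two theorems give the following.

\begin{corollary}\label{corB}
Let $f$ be a real-analytic diffeomorphism of a closed surface.
\begin{enumerate}
\item If $|\det Df^n(p)|=1$ for all saddles $p=f^np$ homoclinically related to $\Orb$, then $f$ preserves a positive analytic density on an open set $U$ as in Theorem~\ref{thmA}.
\item If $\mu$ is an absolutely continuous ergodic measure of positive entropy, then its density agrees $\mu$-almost everywhere with a positive analytic function on an open set.
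\end{enumerate}
\end{corollary}

Both theorems start from solutions along stable and unstable manifolds which agree at transverse intersections. The main tool is a Hartogs-type theorem for two families of disjoint holomorphic curves (Lemma~\ref{cross}). It extends these solutions across the gaps of the two laminations, to a neighbourhood of a typical point. A planar argument then shows that all iterates of these local extensions fit together. Both steps use dimension two, and we do not know what happens in higher dimensions.

For straight lines, Lemma~\ref{cross} is a case of the cross theorem of Bernstein and Siciak, and the use of interpolation series comes from \cite{Si}. Chirka \cite{Ch} proved other Hartogs theorems for curved families. Quadrilaterals bounded by Pesin manifolds were used in \cite{RRTU,BCS}. The transversality estimate in Lemma~\ref{leaf} is that of Bedford, Lyubich and Smillie \cite{BLS}. Analytic germs at a saddle were recovered from periodic data by a different method in \cite{DKL}.

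\section{Preliminaries and Notations}

\subsection{Cocycles and solutions along leaves}
Until Section~\ref{s:ex}, $f$ is a real-analytic diffeomorphism of a closed surface $M$, and $A:M\to GL(X)$ is real-analytic as a map into the real Banach algebra $L(X)$. Let $\mathcal B$ be the complexification of this algebra. Fix a small complex neighbourhood $\widetilde M$ of $M$ to which $f^{\pm1}$ extend as injective holomorphic maps, and $A^{\pm1}$ as bounded Lipschitz holomorphic maps into $\mathcal B$. For $n\ge0$ write
\[
\A^n_x=A(f^{n-1}x)\cdots A(x),\qquad \A^{-n}_x=(\A^n_{f^{-n}x})^{-1}.
\]
The letter $K$ denotes constants which may change from line to line.

\begin{lemma}\label{hol}
Let $x\in M$, $C_0\in GL(X)$ and $C_n=\A^n_xC_0$. Suppose that the forward orbit of $\zeta$ stays in $\widetilde M$ and that
\[
S=\sum_{n\ge0}\|C_n\|\,\|C_n^{-1}\|\,d(f^n\zeta,f^nx)<\infty .
\]
Then $T_n=(\A^n_\zeta)^{-1}C_n$ and $T_n^{-1}$ converge, and $\|T_n^{\pm1}\|\le\|C_0^{\pm1}\|e^{KS}$ for all $n$. The convergence is uniform when $\|C_0^{\pm1}\|$ is bounded and the terms of $S$ are dominated by a fixed summable sequence.
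\end{lemma}

\begin{proof}
We have $T_{n+1}=T_n\cdot C_n^{-1}A(f^n\zeta)^{-1}A(f^nx)C_n$. The second factor and its inverse differ from $\Id$ by at most $K$ times the $n$th term of $S$.
\end{proof}

Let $W^s(x)$ and $W^u(x)$ be the sets of points of $M$ whose forward, respectively backward, orbits approach that of $x$ exponentially fast. Suppose that $C$ solves \eqref{coh} along the orbit of $x$ and that $\|C(f^nx)^{\pm1}\|$ grows subexponentially in $|n|$. By Lemma~\ref{hol} the limits
\begin{equation}\label{Csu}
C^s(\zeta)=\lim_{n\to\infty}(\A^n_\zeta)^{-1}C(f^nx),\qquad
C^u(\zeta)=\lim_{n\to\infty}(\A^{-n}_\zeta)^{-1}C(f^{-n}x)
\end{equation}
exist on $W^s(x)$ and $W^u(x)$ respectively. They solve \eqref{coh} on the iterates of these sets. Moreover $(C^s)^{\pm1}$ is defined, bounded and holomorphic on every holomorphic disc that approaches the orbit of $x$ at a uniform exponential rate. The same holds for $C^u$ in backward time.

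We shall use the uniform Liv\v{s}ic theorem in the following form.

\begin{theorem}[\cite{GG}]\label{GG}
Over a transitive subshift of finite type or a transitive locally maximal hyperbolic set, every H\"older map into $GL(X)$ that satisfies \eqref{per} at all periodic points admits a H\"older solution of \eqref{coh}.
\end{theorem}

\subsection{Hyperbolic measures and homoclinic relations}\label{ss:hyp}
An ergodic measure is \emph{hyperbolic} if its Lyapunov exponents are non-zero. By Ruelle's inequality this is the case when it has positive entropy. If it is hyperbolic and non-atomic, its exponents have opposite signs \cite{Ka}, and we call them $\lambda^u>0>-\lambda^s$. For almost every $x$ the sets $W^s(x)$ and $W^u(x)$ are then injectively immersed lines.

Two ergodic measures with exponents of opposite signs are \emph{homoclinically related} if typical unstable manifolds of each have transverse intersections with typical stable manifolds of the other. We identify the orbit of a saddle with its invariant measure. The following facts can be found in \cite{BCS}.
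\begin{enumerate}
\item[(H1)] Homoclinic relation is an equivalence relation.
\item[(H2)] Finitely many homoclinically related orbits of saddles, together with finitely many transverse intersections of their stable and unstable manifolds, lie in a transitive locally maximal hyperbolic set. All periodic orbits in this set are homoclinically related.
\item[(H3)] If a $C^\infty$ diffeomorphism of a closed surface is topologically transitive, then all its ergodic measures of positive entropy are homoclinically related.
\end{enumerate}

\subsection{Holomorphic Pesin charts}
Let $\mu$ be a non-atomic ergodic hyperbolic measure. We use the maximum norm on $\mathbb C^2$ and write $\D_r=\{|z|<r\}$, $\D=\D_1$. Fix $\varepsilon>0$, small in terms of $\lambda^u$ and $\lambda^s$.

The construction of Lyapunov charts \cite[Theorem S.3.1]{KH} needs only a bound on the second derivatives of $f$. It can therefore be carried out in analytic coordinates with complex variables. After rescaling, it gives an invariant set $\mathcal R$ of full measure and a measurable family $(\Psi_x)_{x\in\mathcal R}$ of $1$-Lipschitz holomorphic embeddings of a large fixed bidisc into $\widetilde M$. They commute with complex conjugation, $\Psi_x(0)=x$, and on $\D_2^2$ the maps $F_x=\Psi_{fx}^{-1}\circ f\circ\Psi_x$ have the form
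\begin{equation}\label{chart}
\begin{gathered}
F_x(z,w)=(a_xz,b_xw)+h_x(z,w),\qquad \|h_x\|_{C^1}\le\varepsilon,\\
\bigl|\log|a_x|-\lambda^u\bigr|\le\varepsilon,\qquad \bigl|\log|b_x|+\lambda^s\bigr|\le\varepsilon .
\end{gathered}
\end{equation}
By Lusin's theorem there is a compact set $\Lambda\subset\mathcal R$ of positive measure on which the charts are as close to each other as we wish. We replace all the charts at points of $\Lambda$ by a single one, $\Psi$. After renaming $\varepsilon$, \eqref{chart} still holds and $|\Psi_x^{-1}(x)|\le\varepsilon$. We call $(\Lambda,\Psi)$ a \emph{block} for $\mu$.

A \emph{vertical disc} at $x$ is a graph $\{z=g(w)\}$, where $g:\D\to\D$ is holomorphic, real on the real axis, and $|g'|\le1$. We identify $g$ with its graph and with the image of this graph under $\Psi_x$. \emph{Horizontal discs} $\{w=k(z)\}$ are defined in the same way.

\begin{lemma}\label{graph}
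There is $\vartheta\in(\varepsilon,1)$ with the following property. If $g$ is a vertical disc at $fx$, then $\D^2\cap F_x^{-1}(g)$ is a vertical disc $\Gamma_xg$ at $x$. It satisfies $|\Gamma_xg|\le\vartheta$ and $|(\Gamma_xg)'|\le\vartheta$, and $F_x$ is $\vartheta$-Lipschitz on it. Put $\sep(g_1,g_2)=\min_{|w|\le\vartheta}|g_1-g_2|$. Then, everywhere on $\D$,
\begin{equation}\label{rates}
e^{-1.1\lambda^u}\sep(g_1,g_2)\le|\Gamma_xg_1-\Gamma_xg_2|\le e^{-0.9\lambda^u}\max_{|w|\le\vartheta}|g_1-g_2| .
\end{equation}
The same statements hold for forward images of horizontal discs, with $\lambda^s$ in place of $\lambda^u$.
\end{lemma}

\begin{proof}
Write $F_x=(az+h_1,\,bw+h_2)$. For $w\in\D$, the number $z=\Gamma_xg(w)$ is the solution of
\[
z=a^{-1}\bigl(g(bw+h_2(z,w))-h_1(z,w)\bigr).
\]
The right side is a contraction of $\overline\D$ with values of modulus at most $(1+\varepsilon)/|a|$, and it evaluates $g$ only at points of modulus at most $|b|+\varepsilon$. So the solution exists, is unique and is holomorphic in $w$. Differentiation gives $|(\Gamma_xg)'|\le(|b|+2\varepsilon)/(|a|-2\varepsilon)$. Along $\Gamma_xg$, differences of second coordinates are multiplied by at most $|b|+\varepsilon$. Finally, subtracting the equations for $g_1$ and $g_2$ gives
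\[
a(z_1-z_2)=(g_1-g_2)(w')+O(\varepsilon|z_1-z_2|),\qquad |w'|\le|b|+\varepsilon .
\]
This proves \eqref{rates} for small $\varepsilon$. Horizontal discs are treated in the same way.
\end{proof}

Put $\Gamma^n_x=\Gamma_x\Gamma_{fx}\cdots\Gamma_{f^{n-1}x}$. By \eqref{rates}, for any vertical discs $g_n$ at $f^nx$, the discs $\Gamma^n_xg_n$ converge to a vertical disc $\sigma_x$ which depends only on $x$. It contains $x$, and $d(f^n\zeta,f^nx)\le2\vartheta^n$ for $\zeta\in\sigma_x$. Its real part is a local stable manifold: every point of $W^s(x)$ is eventually mapped into $\sigma_{f^nx}$. In particular $W^s(x)$ is an analytic curve. The horizontal disc $\tau_x$ is defined symmetrically. A vertical and a horizontal disc whose values and slopes are bounded by $\vartheta$ meet in exactly one point. This point is real and the intersection is transverse.

A \emph{loop} is a pair $\ell=(x,n)$ with $n\ge1$ and $x,f^nx\in\Lambda$. The transform $\Gamma_\ell=\Gamma^n_x$ acts on the vertical discs of the chart $\Psi$. Every finite concatenation of loops has one invariant vertical disc and one invariant horizontal disc. They meet at a saddle $p$, and we denote them by $\sigma_p$ and $\tau_p$. Let $\mathcal P$ be the set of these saddles. They are homoclinically related to $\mu$, because their discs cross $\tau_x$ and $\sigma_x$ for all $x\in\Lambda$.

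Let $\mathcal S$ be the closure, under locally uniform convergence, of the set of discs $\Gamma_{\ell_1}\cdots\Gamma_{\ell_k}\sigma_p$ with $k\ge0$ and $p\in\mathcal P$. It is preserved by every $\Gamma_\ell$, and $\sigma_x\in\mathcal S$ if $x\in\Lambda$ returns to $\Lambda$ infinitely often. Here and below, every notion for vertical discs has a counterpart for horizontal discs, which we use without further comment.

\begin{lemma}\label{lam}
\begin{enumerate}
\item[(a)] Two discs of $\mathcal S$ are either equal or disjoint.
\item[(b)] There is $K$ such that, for distinct $g_1,g_2\in\mathcal S$ and $|w|\le\vartheta$, the number $\delta=|g_1(w)-g_2(w)|$ satisfies
\[
\sep(g_1,g_2)\ge2(\delta/2)^K,\qquad |g_1'(w)-g_2'(w)|\le K\delta\log(2/\delta).
\]
\item[(c)] There is a set $\Lambda_0\subset\Lambda$ of full measure in $\Lambda$, whose points return to $\Lambda$ infinitely often in the past and in the future, such that for $x\in\Lambda_0$ the disc $\sigma_x$ is a limit from each side of other discs $\sigma_y$, $y\in\Lambda_0$. The same holds for $\tau_x$.
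\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that two discs of the form $\Gamma_{\ell_1}\cdots\Gamma_{\ell_k}\sigma_p$ meet. A large iterate of $f$ maps both into the local complex stable curve of one and the same saddle. So they coincide near the common point, and hence everywhere. By Hurwitz's theorem the alternative passes to the closure.

(b) Apply Harnack's inequality and its gradient form to the positive harmonic function $\log(2/|g_1-g_2|)$.

(c) Each disc $\sigma_x$ has measure zero. Otherwise its iterates would have a fixed positive measure and diameters tending to zero, and $\mu$ would have an atom. By (a), the image of $\mu|_\Lambda$ under $x\mapsto\sigma_x(0)\in\mathbb R$ is therefore non-atomic. So almost every value $\sigma_x(0)$ has the property that all its one-sided neighbourhoods have positive measure. By Harnack's inequality, convergence at $0$ implies locally uniform convergence.
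\end{proof}

\section{Proof of Theorem \ref{thmA}}

The first three subsections prove an extension theorem which will also be used for Theorem~\ref{thmB}.

\subsection{A cross theorem for curved discs}

\begin{lemma}\label{cross}
Let $g_i$ and $k_j$ $(i,j\ge1)$ be holomorphic functions near $\overline\D$. Suppose that on $\overline\D$ we have $|g_i|\le\rho_1$, $|k_j|\le\rho_2$ and
\[
\prod_{l\le m,\ l\ne i}|g_i-g_l|\ge c_1^m,\qquad
\prod_{l\le m,\ l\ne i}|k_i-k_l|\ge c_2^m\qquad(1\le i\le m).
\]
Put $r_\nu=\sqrt{c_\nu}/2$, and assume that $0<4\rho_\nu\le r_\nu\le1/100$ for $\nu=1,2$. Let $\varphi$ be a bounded map into a complex Banach space, defined on the union of the graphs $\{z=g_i(w)\}$ and $\{w=k_j(z)\}$ and holomorphic on each of them. Then there is a holomorphic map on $N=\D_{r_1/2}\times\D_{r_2/2}$ which agrees with $\varphi$ on the part of each graph that lies in $N$.
\end{lemma}

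\begin{proof}
The graphs of $g_i$ and $k_j$ meet in exactly one point $x_{ij}$. By Cauchy's estimate, $|g_i'|$ and $|k_j'|$ are at most $1/2$ there. Put
\[
P_m=\prod_{i\le m}(z-g_i(w)),\qquad Q_n=\prod_{j\le n}(w-k_j(z)),\qquad P_0=Q_0=1 .
\]
We have $P_aQ_b(x_{ij})\ne0$ exactly when $a<i$ and $b<j$. Hence there are unique vectors $\alpha_{ab}$ $(a,b\ge0)$ with
\begin{equation}\label{newton}
\varphi(x_{ij})=\sum_{a<i,\ b<j}\alpha_{ab}\,P_aQ_b(x_{ij})\qquad\text{for all } i,j .
\end{equation}
We shall estimate them. For $m,n\ge0$ let $J_{mn}$ be the Jacobian determinant of $(P_{m+1},Q_{n+1})$, and define
\[
L_{mn}(\psi)=\sum_{i\le m+1}\ \sum_{j\le n+1}\frac{\psi(x_{ij})}{J_{mn}(x_{ij})} .
\]
At the point $x_{ij}$ we have $J_{mn}=(1-g_i'k_j')\prod_{l\ne i}(g_i-g_l)\prod_{l\ne j}(k_j-k_l)$. So the residue theorem on each vertical graph gives
\begin{equation}\label{res}
L_{mn}(\varphi)=\sum_{i\le m+1}\frac1{2\pi\sqrt{-1}}\int_{|w|=1}
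\frac{\varphi(g_i(w),w)\,dw}{Q_{n+1}(g_i(w),w)\prod_{l\le m+1,\,l\ne i}(g_i-g_l)(w)} .
\end{equation}
Let $B=\sup\|\varphi\|$. Since $|Q_{n+1}|\ge2^{-n-1}$ on the contour,
\[
\|L_{mn}(\varphi)\|\le B(m+1)\,c_1^{-m-1}\,2^{n+1}.
\]
Computing the same sum on the horizontal graphs gives the bound $B(n+1)c_2^{-n-1}2^{m+1}$. The geometric mean of the two bounds yields
\begin{equation}\label{Lphi}
\|L_{mn}(\varphi)\|\le B\,r_1^{-m-1}r_2^{-n-1}.
\end{equation}

Now let $\psi$ be holomorphic near $\overline\D^2$. Taking residues in $z$ and then using \eqref{res}, we get
\[
L_{mn}(\psi)=\frac1{(2\pi\sqrt{-1})^2}\iint_{|z|=|w|=1}\frac{\psi\,dz\,dw}{P_{m+1}Q_{n+1}} .
\]
Therefore $|L_{mn}(P_aQ_b)|\le4\cdot2^{m-a}2^{n-b}$ for $a\le m$ and $b\le n$. Directly from the definition,
\[
|L_{mn}(P_mQ_n)|=|1-g_{m+1}'k_{n+1}'|^{-1}\ge1/2 ,
\]
where the derivatives are taken at $x_{m+1,n+1}$. Applying $L_{mn}$ to \eqref{newton}, we obtain
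\[
\|\alpha_{mn}\|\le2\|L_{mn}(\varphi)\|+8\sum 2^{m-a}2^{n-b}\|\alpha_{ab}\| ,
\]
where the sum is over $a\le m$, $b\le n$, $(a,b)\ne(m,n)$. Put $\beta_{mn}=\|\alpha_{mn}\|r_1^mr_2^n$. By \eqref{Lphi},
\[
\beta_{mn}\le\frac{2B}{r_1r_2}+8\Bigl(\frac1{(1-2r_1)(1-2r_2)}-1\Bigr)\max\beta_{ab}
\le\frac{2B}{r_1r_2}+\frac12\max\beta_{ab},
\]
with the maximum over the same indices. By induction, $\beta_{mn}\le4B/(r_1r_2)$.

On $N$ we have $|P_a|\le(3r_1/4)^a$ and $|Q_b|\le(3r_2/4)^b$. So $\sum\alpha_{ab}P_aQ_b$ converges uniformly on $N$. Its sum agrees with $\varphi$ at all the points $x_{ij}$. Each graph contains infinitely many of these points, in a compact subset of $N$, and the identity theorem finishes the proof.
\end{proof}

The domain $N$ does not depend on $B$. This is what allows us to apply the lemma to discs that have been pulled back by a high iterate of $f$.

\subsection{Local solutions}

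\begin{definition}
A \emph{coherent system} consists of an $f$-invariant family $\W^s$ of stable manifolds, an $f$-invariant family $\W^u$ of unstable manifolds, and maps $C^s,C^u$ into $GL(X)$ defined on their respective unions. The members of the families are called \emph{leaves}. We require that:
\begin{enumerate}
\item the leaves are injectively immersed analytic lines, with diameters bounded below by some $d_0>0$;
\item $C^s$ and $C^u$ are analytic along leaves and solve \eqref{coh};
\item $C^s=C^u$ at every transverse intersection of a leaf of $\W^s$ with a leaf of $\W^u$.
\end{enumerate}
\end{definition}

Fix a coherent system. In a given block, a vertical disc $g\in\mathcal S$ is \emph{admissible} if its real part is an arc of a leaf of $\W^s$, and $(C^s)^{\pm1}$ extend from this arc to bounded holomorphic maps on $g$. A sequence $(g_i)_{i\ge1}$ of admissible discs is \emph{thick} if these extensions are uniformly bounded and there is $c>0$ such that
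\begin{equation}\label{thick}
\prod_{l\le m,\ l\ne i}\sep(g_i,g_l)\ge c^m\qquad(1\le i\le m).
\end{equation}
By \eqref{coh}, if $g$ is admissible and $\ell$ is a loop, then $\Gamma_\ell g$ is admissible. The bounds grow by a factor which depends only on $\ell$.

\begin{theorem}\label{ext}
For every coherent system there are an invariant open set $U$ and a real-analytic solution $\widehat C:U\to GL(X)$ of \eqref{coh} with the following properties.
\begin{enumerate}
\item $\widehat C$ agrees with $C^s$ and $C^u$ at all points of $U$ that lie on the corresponding leaves.
\item $\mu(U)=1$ for every non-atomic ergodic hyperbolic measure $\mu$ which has a block containing a thick sequence of vertical discs and a thick sequence of horizontal discs.
\end{enumerate}
\end{theorem}

A \emph{box} is an open set of diameter less than $d_0$ of the form
\[
Q=\Psi\bigl\{(z,w)\in(-1,1)^2:\ g_-(w)<z<g_+(w),\ k_-(z)<w<k_+(z)\bigr\},
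\]
together with an analytic map $C_Q$ from a neighbourhood of $\overline Q$ to $GL(X)$. Here $\Psi$ is the chart of some block, and we require the following. The discs $g_-<g_+$ belong to $\mathcal S$. Each of them is a limit, from the side of $Q$, of other discs of $\mathcal S$ which are admissible and on whose intersection with $Q$ we have $C_Q=C^s$. The discs $k_-<k_+$ satisfy the symmetric condition with $C^u$. We call these approximating discs the \emph{inner discs} of $Q$.

\begin{lemma}\label{box}
If a block $(\Lambda,\Psi)$ contains thick sequences $(g_i)$ and $(k_j)$ of vertical and horizontal discs, then every point $x\in\Lambda_0$ lies in a box.
\end{lemma}

\begin{proof}
We first straighten the two discs through $x$. In the chart $\Psi$, the map
\[
T(z,w)=(z-\sigma_x(w),\,w-\tau_x(z))
\]
is a bi-Lipschitz biholomorphism onto its image, and it commutes with conjugation. It sends $x$ to $0$ and $\sigma_x,\tau_x$ into the axes. Let $g\in\mathcal S$ be close to $\sigma_x$. The map $w\mapsto w-\tau_x(g(w))$ differs from the identity by a $\vartheta$-Lipschitz map. So $T(g)$ is the graph of a function $\widetilde g$ over a fixed neighbourhood of $0$ in the second axis. After multiplying $T$ by a constant, we may assume that this neighbourhood contains $\overline\D$ and corresponds to points with $|w|\le\vartheta$. There is then $\kappa\in(0,1)$ such that, on $\overline\D$,
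\[
|\widetilde g|\le\kappa^{-1}\max_{|w|\le\vartheta}|g-\sigma_x|,\qquad
|\widetilde g-\widetilde g_*|\ge\kappa\sep(g,g_*)
\]
for all $g,g_*\in\mathcal S$ close to $\sigma_x$. The same is true for horizontal discs close to $\tau_x$.

Take a large $n$ with $f^nx\in\Lambda$. The discs $\Gamma^n_xg_i$ are admissible, with bounds independent of $i$. Since $\sigma_x=\Gamma^n_x\sigma_{f^nx}$, it follows from \eqref{rates} and \eqref{thick} that their images under $T$ satisfy the hypotheses of Lemma~\ref{cross} with
\[
\rho_1=2\kappa^{-1}e^{-0.9\lambda^un},\qquad c_1=c\,\kappa\,e^{-1.1\lambda^un}.
\]
Indeed, $r_1$ is of order $e^{-0.55\lambda^un}$, so $4\rho_1\le r_1\le1/100$ for large $n$. In the same way, push the discs $k_j$ forward from a point $f^{-n'}x\in\Lambda$ with $n'$ large. The two families meet at real points, transversally, so $C^s=C^u$ at these points.

Lemma~\ref{cross} now gives a holomorphic map $C_N$ on a neighbourhood $N$ of $x$ which extends $C^s$ and $C^u$ from these discs. It also gives a holomorphic extension of their inverses. A holomorphic map on $N$ that vanishes on all our vertical discs is zero, since it has an accumulating set of zeros on every horizontal line. It follows that the two extensions are inverse to each other and that $C_N$ commutes with conjugation. Thus $C_N$ maps real points into $GL(X)$.

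Let $g$ be any admissible vertical disc so close to $\sigma_x$ that $|\widetilde g|<r_1/4$. It meets each of our horizontal discs at a real point of $N$, transversally, and there $C^s=C^u=C_N$. These points are distinct and stay in a compact subset of $N$. Hence $C_N=C^s$ on $g\cap N$. Likewise $C_N=C^u$ on every admissible horizontal disc close to $\tau_x$.

Finally, by Lemma~\ref{lam}(c), we can choose discs $g_\pm=\sigma_{y_\pm}$ and $k_\pm=\tau_{y'_\pm}$, with $y_\pm,y'_\pm\in\Lambda_0$, on the two sides of $\sigma_x$ and $\tau_x$ and as close to them as we wish. They bound a small open set $Q\ni x$ with $\overline Q\subset N$. Each $g_\pm$ is a limit from the side of $Q$ of discs $\sigma_y$ with $y\in\Lambda_0$. Each such $\sigma_y$ is a limit of admissible discs $\Gamma^m_yg_1$ with $f^my\in\Lambda$. The same holds for $k_\pm$. So $Q$ is a box, with $C_Q=C_N$.
\end{proof}

\subsection{Gluing the local solutions}

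\begin{lemma}\label{leaf}
Let $Q$ be a box. Then $C_Q=C^u$ on $Q\cap L$ for every $L\in\W^u$, and $C_Q=C^s$ on $Q\cap L$ for every $L\in\W^s$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $L\in\W^u$. Let $\gamma$ be an analytic parametrization of $L$ with $\gamma(t_0)\in Q$. The leaf has larger diameter than $Q$. So, after reversing $\gamma$ if necessary, it has a first exit time $t_1>t_0$.

We claim that $\gamma(t_1)$ lies on $g_-$ or $g_+$. Otherwise it lies on $k_-$ or $k_+$, and $\gamma([t_0,t_1))$ meets infinitely many horizontal inner discs. Distinct unstable manifolds are disjoint, so the real parts of these discs are arcs of $L$. Each of them meets $Q$ in an arc of $L$ with both endpoints on $\partial Q$. Such an arc contains $\gamma([t_0,t_1))$ as soon as it meets it. This cannot happen for two disjoint discs, and the claim follows.

Let $g$ be the vertical side containing $\gamma(t_1)$, and let $g_m\to g$ be inner discs. Write $\gamma(t)=(z(t),w(t))$ in the chart, and put
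\[
\Phi(t)=z(t)-g(w(t)),\qquad \psi_m(t)=(g_m-g)(w(t)).
\]
The analytic function $\Phi$ vanishes at $t_1$ and nowhere on $[t_0,t_1)$. For large $m$ the curve meets $g_m$ at some time $s_m\in(t_0,t_1)$. Then $\Phi(s_m)=\psi_m(s_m)\to0$, so $s_m\to t_1$.

If this intersection is not transverse, then also $\Phi'(s_m)=\psi_m'(s_m)$. Lemma~\ref{lam}(b) then gives
\[
\Bigl|\frac{\Phi'(s_m)}{\Phi(s_m)}\Bigr|\le K\log\frac2{|\Phi(s_m)|}.
\]
The left side is of order $|s_m-t_1|^{-1}$, and the right side is of order $\log|s_m-t_1|^{-1}$. So the intersection is transverse for all large $m$. Hence $C^u=C^s=C_Q$ at $\gamma(s_m)$. The maps $C^u\circ\gamma$ and $C_Q\circ\gamma$ are analytic near $[t_0,t_1]$, and so they coincide at $t_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
For a box $Q$ and $n\in\mathbb Z$, define an analytic map $C_{Q,n}$ near $f^n\overline Q$ by
\[
C_{Q,n}(f^ny)=\A^n_y\,C_Q(y).
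\]
By Lemma~\ref{leaf} and the invariance of the coherent system, $C_{Q,n}$ agrees with $C^s$ and $C^u$ on all leaves in $f^nQ$.

We show that any two of these maps agree on the overlap of their open sets. Let $V$ be a component of $f^nQ\cap f^{n'}Q'$. Its boundary is infinite, because a finite set does not separate a surface. This boundary lies in the union $Y$ of the eight sides of $f^nQ$ and $f^{n'}Q'$. The sides are compact pieces of analytic curves, so any two of them meet in finitely many points and arcs. Hence we can choose $b\in\partial V$, not a corner, near which $Y$ is a single analytic arc. This arc cuts a small disc around $b$ into two halves, and at least one half, $D^+$, lies in $V$.

Say that $b$ lies on a side of $f^nQ$. The images under $f^n$ of the inner discs of $Q$ give infinitely many disjoint arcs of leaves which cross $D^+$ and converge to this side. On these arcs $C_{Q,n}$ and $C_{Q',n'}$ agree, since both equal $C^s$, or both equal $C^u$. The two maps are analytic near $b$. On every short segment transverse to $Y$ near $b$, their difference has zeros accumulating at $Y$. So it vanishes near $b$, and therefore on the connected set $V$.

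Let $U$ be the union of all iterates of all boxes. The maps $C_{Q,n}$ define an analytic map $\widehat C:U\to GL(X)$. It solves \eqref{coh} by construction, and it has property (1). If $\mu$ is as in (2), then $\mu(U)>0$ by Lemma~\ref{box}, and $\mu(U)=1$ by ergodicity.
\end{proof}

\subsection{The coherent system of a homoclinic class}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $H$ be the set of saddles whose orbits are homoclinically related to $\Orb$. Let $\W^s$ and $\W^u$ be the families of their stable and unstable manifolds. By the inclination lemma, the closure of each leaf contains the stable or unstable manifold of a point of $\Orb$. So the diameters of the leaves are bounded below.

\smallskip
\emph{Step 1: a coherent system.} Set $C(p)=\Id$ at one point $p\in\Orb$, and extend $C$ along $\Orb$ by \eqref{coh}. This is possible by \eqref{per}. Formula \eqref{Csu} then defines $C^s$ and $C^u$ on the leaves of $\Orb$.

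In every other orbit of $H$, choose a point $q$ and a transverse intersection $w_q\in W^u(\Orb)\cap W^s(q)$. In \eqref{Csu}, $C^s(w_q)$ is a fixed invertible operator times $C(q)$. So there is exactly one value of $C(q)$ for which $C^s(w_q)=C^u(w_q)$. Extend $C$ along the orbit of $q$, and use \eqref{Csu} to define $C^s$ and $C^u$ on all leaves. These maps solve \eqref{coh}. They are analytic along leaves, because they are holomorphic on local complex stable and unstable curves.

Let $w\in W^u(q)\cap W^s(q')$ be a transverse intersection, with $q,q'\in H$. By (H2) there is a transitive locally maximal hyperbolic set $\Omega$ containing $\Orb$, $q$, $q'$, $w$, and the points chosen above for the orbits of $q$ and $q'$. By Theorem~\ref{GG} there is a continuous solution $C_\Omega$ on $\Omega$, and we normalize it by $C_\Omega(p)=\Id$.

If $x\in\Omega$ and $\zeta\in\Omega\cap W^s(x)$, then $C_\Omega(\zeta)=\lim(\A^n_\zeta)^{-1}C_\Omega(f^nx)$, since $C_\Omega$ is continuous and $(\A^n_\zeta)^{-1}$ is bounded. The same holds along unstable manifolds. Applying this at the chosen points shows that $C_\Omega=C$ at $q$ and $q'$. Applying it at $w$ then gives $C^u(w)=C_\Omega(w)=C^s(w)$. So the system is coherent.

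\smallskip
\emph{Step 2: a sequence of well separated discs.} Let $\mu$ be a non-atomic ergodic hyperbolic measure homoclinically related to $\Orb$, and let $(\Lambda,\Psi)$ be a block. By (H1), $\mathcal P\subset H$. Choose $x_0,x_1\in\Lambda_0$ with disjoint stable discs, and loops $\ell_0=(x_0,n_0)$ and $\ell_1=(x_1,n_1)$. If $n_0$ and $n_1$ are large, there is $\delta\in(0,1)$ such that
\[
\sep(\Gamma_{\ell_0}g,\Gamma_{\ell_1}g_*)\ge\delta\qquad\text{for all vertical discs } g,g_* .
\]
Let $p_0\in\mathcal P$ be the saddle of the loop $\ell_0$. For an integer $i\ge1$ with binary expansion $i=\sum_{t=0}^{e}\omega_t2^t$, put
\[
g_i=\Gamma_{\ell_{\omega_0}}\Gamma_{\ell_{\omega_1}}\cdots\Gamma_{\ell_{\omega_e}}\sigma_{p_0}.
\]
Appending zeros to the expansion does not change this disc, since $\Gamma_{\ell_0}\sigma_{p_0}=\sigma_{p_0}$.

Let $v$ be the $2$-adic valuation, and let $\theta=e^{-1.1\lambda^u\max(n_0,n_1)}$. The expansions of $i\ne l$ first differ at the place $v(i-l)$. So \eqref{rates} gives $\sep(g_i,g_l)\ge\delta\,\theta^{v(i-l)}$. Moreover
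\[
\sum_{l\le m,\ l\ne i}v(i-l)=v\bigl((i-1)!\bigr)+v\bigl((m-i)!\bigr)\le m .
\]
Thus \eqref{thick} holds with $c=\delta\theta$.

\smallskip
\emph{Step 3: uniform bounds.} Each $g_i$ lies in the complex stable curve of a point $q_i$ in the orbit of $p_0$. On it, $C^s$ extends as $\lim(\A^n_\zeta)^{-1}C(f^nq_i)$. So it suffices to bound $(\A^n_\zeta)^{\pm1}$ uniformly in $n\ge0$, $i$ and $\zeta\in g_i$.

For $\omega\in\{0,1\}^{\mathbb Z}$, the loops $\ell_{\omega_0},\ell_{\omega_1},\dots$ determine a limiting vertical disc, and the loops $\dots,\ell_{\omega_{-2}},\ell_{\omega_{-1}}$ determine a limiting horizontal disc. Let $\pi(\omega)$ be their intersection. By Lemma~\ref{graph} the map $\pi$ is H\"older continuous, and $f^{n_{\omega_0}}\pi(\omega)$ is the image under $\pi$ of the shifted sequence. Periodic sequences are sent into $\mathcal P$.

So Theorem~\ref{GG} applies to the map $\omega\mapsto\A^{n_{\omega_0}}_{\pi(\omega)}$ over the full shift. It follows that $(\A^n_y)^{\pm1}$ is bounded uniformly in $n\ge0$ and in $y$ in the image of $\pi$. Each $g_i$ contains such a point $y$, and $d(f^n\zeta,f^ny)\le2\vartheta^n$ for $\zeta\in g_i$. Lemma~\ref{hol}, with $x=y$ and $C_0=\Id$, gives the required bound.

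Hence $(g_i)$ is thick. A thick sequence of horizontal discs is obtained in the same way, and Theorem~\ref{ext} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
By the variational principle there is an ergodic measure of positive entropy. It is homoclinically related to the orbit $\Orb$ of a saddle. By (H1) and (H3), so is every ergodic measure of positive entropy. Let $U$ be given by Theorem~\ref{thmA}, and put $Z=M\setminus U$. The set $U$ is non-empty, open and invariant, hence dense. The set $Z$ carries no ergodic measure of positive entropy, so $h_{\mathrm{top}}(f|_Z)=0$.
\end{proof}

\section{Proof of Theorem \ref{thmB}}

We use the following results of Ledrappier and Young \cite{LY}. An ergodic SRB measure on a surface has entropy $\lambda^u>0$, so it is hyperbolic and non-atomic. Its conditional measures on unstable manifolds are equivalent to arc length. In particular, a set of full measure contains Lebesgue-almost every point of $W^u(y)$, for $\mu$-almost every $y$. Finally, the conditional measures on both stable and unstable manifolds have positive pointwise dimension.

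Fix a block $(\Lambda,\Psi)$. We shall construct a coherent system from $C$.

\subsection{Extending $C$ along leaves}
Choose a compact set $E$ with $\mu(E)>1/2$ on which $C$ is continuous. By \eqref{coh}, the function $\log\|C\circ f\|-\log\|C\|$ is essentially bounded. Its Birkhoff averages therefore converge almost everywhere, and the limit is zero because almost every orbit returns to $E$ infinitely often. The same argument applies to $C^{-1}$ and to negative times.

So there is an invariant set $\mathcal G\subset\mathcal R$ of full measure such that, for $x\in\mathcal G$:
\begin{itemize}
\item \eqref{coh} holds along the orbit of $x$;
\item $\|C(f^nx)^{\pm1}\|$ grows subexponentially in $|n|$;
\item the forward and backward orbits of $x$ visit $E$ with frequency $\mu(E)$.
\end{itemize}

For $x\in\mathcal G$, formula \eqref{Csu} defines an analytic map $C^s_x$ on $W^s(x)$, holomorphic on $\sigma_x$. Suppose that $y\in\mathcal G\cap W^s(x)$. Then $f^nx$ and $f^ny$ both lie in $E$ for infinitely many $n>0$, and so
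\[
C^s_y(\zeta)^{-1}C^s_x(\zeta)=\lim_{n\to\infty}C(f^ny)^{-1}C(f^nx)=\Id .
\]
We thus get a single map $C^s$ on the stable manifolds of the points of $\mathcal G$, and $C^s=C$ on $\mathcal G$. In the same way we get $C^u$, with $C^u=C$ on $\mathcal G$.

By Lusin's theorem there is a compact set $\Lambda_1\subset\Lambda_0\cap\mathcal G$ of positive measure on which $C$, $\sigma_x$ and $\tau_x$ are continuous in $x$, and on which $\|C(f^nx)^{\pm1}\|\le K\vartheta^{-|n|/4}$ for all $n$. For $x\in\Lambda_1$, the convergence in Lemma~\ref{hol} is uniform on $\sigma_x$ and $\tau_x$. Hence $(C^s)^{\pm1}|_{\sigma_x}$ and $(C^u)^{\pm1}|_{\tau_x}$ are uniformly bounded and depend continuously on $x\in\Lambda_1$.

Almost every $x\in\Lambda_1$ is a Lebesgue density point of $\Lambda_1$ in the real part of $\tau_x$, and has the property that Lebesgue-almost every point of $W^u(x)$ lies in $\mathcal G$. Let $\Lambda_2$ be a set of such points, of full measure in $\Lambda_1$, all of which return to $\Lambda_2$ infinitely often in the past and in the future. Let $\W^s$ and $\W^u$ consist of the stable and unstable manifolds of all iterates of points of $\Lambda_2$.

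\begin{lemma}
The families $\W^s,\W^u$ and the maps $C^s,C^u$ form a coherent system.
\end{lemma}

\begin{proof}
We first bound the diameters. Fix a loop of length $n_0$. Every leaf of $\W^u$ contains $f^n(\tau_y\cap M)$ for some $y\in\Lambda$ and $n\ge0$. Write $n=mn_0+j$ with $0\le j<n_0$. Transforming $\tau_y$ along the fixed loop $m$ times gives a horizontal disc $k\subset f^{mn_0}(\tau_y)$. So the leaf contains $f^j(k\cap M)$, whose diameter is bounded below independently of $k$ and $j$. Stable leaves are treated in the same way.

Now let $w$ be a transverse intersection of $L\in\W^u$ with a leaf of $\W^s$. After applying a large iterate of $f$, we may assume that $w\in\sigma_x$ with $x\in\Lambda_2$. For $x'\in\Lambda_1\cap\tau_x$ close to $x$, the disc $\sigma_{x'}$ meets $L$ at a point $w(x')$ close to $w$ in $L$.

By the absolute continuity of the stable lamination \cite[Chapter 8]{BP}, the preimage under $x'\mapsto w(x')$ of a Lebesgue null subset of $L$ is null. Since $x$ is a density point, there is a sequence $x_m\to x$ in $\Lambda_1\cap\tau_x$ with $w(x_m)\in\mathcal G$. At these points $C^s=C=C^u$. Letting $m\to\infty$, and using the continuity of $C^s|_{\sigma_{x'}}$ in $x'$, we obtain $C^s(w)=C^u(w)$.
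\end{proof}

\subsection{Thick sequences}

\begin{lemma}
The block $(\Lambda,\Psi)$ contains thick sequences of vertical and horizontal discs.
\end{lemma}

\begin{proof}
The discs $\sigma_y$ with $y\in\Lambda_2$ are admissible, with uniform bounds. So only \eqref{thick} has to be arranged.

The unstable conditional measures have positive pointwise dimension. By restricting one of them, we find a point $x\in\Lambda_2$, a number $\eta>0$ and a probability measure $\nu$ on $\Lambda_2\cap\tau_x$ such that $\nu(B(y,t))\le Kt^\eta$ for all $y$ and all $t>0$. Here distances are measured in the chart.

Let $y=(z,w)$ and $y'=(z',w')$ be two points of $\Lambda_2\cap\tau_x$. All slopes are at most $\vartheta$, so
\[
|\sigma_y(w)-\sigma_{y'}(w)|\ge|z-z'|-\vartheta|w-w'|\ge(1-\vartheta^2)\,|y-y'| .
\]
By Lemma~\ref{lam}(b), $\sep(\sigma_y,\sigma_{y'})$ is bounded below by a constant times a fixed power of $|y-y'|$. Hence there are $s>0$ and $K_1$ such that
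\[
\int\sep(\sigma_y,\sigma_{y'})^{-s}\,d\nu(y')\le K_1\qquad\text{for all } y\in\Lambda_2\cap\tau_x .
\]
Choose $y_1,y_2,\dots$ independently with law $\nu$, and put $g_i=\sigma_{y_i}$. By Markov's inequality, \eqref{thick} fails for a given pair $(i,m)$ with probability at most $c^{sm}K_1^{m-1}$. For small $c$ we have $\sum_{m\ge1}m\,c^{sm}K_1^{m-1}<1$. So some choice gives a thick sequence. For horizontal discs, use the stable conditional measures in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By the last two lemmas and Theorem~\ref{ext}, there is an analytic solution $\widehat C$ on an invariant open set $U$ with $\mu(U)=1$. Almost every point $y\in U$ belongs to $\mathcal G$ and to a leaf of $\W^u$. At such a point, $\widehat C(y)=C^u(y)=C(y)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
Fix an analytic Riemannian metric, and take $X=\mathbb R$ and $A=|\det Df|^{-1}$. The solutions of \eqref{coh} are then the invariant densities, up to sign. Part (1) follows from Theorem~\ref{thmA}. An absolutely continuous hyperbolic measure is an SRB measure \cite{BP}, and its density solves \eqref{coh} almost everywhere. So part (2) follows from Theorem~\ref{thmB}.
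\end{proof}

\section{Proof of Proposition \ref{propC}}\label{s:ex}

We build a horseshoe which is accumulated by open sets of periodic points, and then let orbits drift slowly inside these sets.

For $d\in\{-1,0,1\}$ put $\iota_d(t)=(t+6d)/10$. Let $\beta$ be a $C^\infty$ diffeomorphism of $M$ which, in some chart, is given by $\beta(x,y)=(\iota_d^{-1}x,\iota_dy)$ near each of the three strips $\iota_d([-1,1])\times[-1,1]$. Let $R$ be a diffeomorphism which equals $(x,y)\mapsto(y,-x)$ on the disc of radius $0.2$ and is the identity outside the disc of radius $0.3$. Put $f_0=\beta\circ R$. The horseshoe $\Omega$ of $\beta$ with symbols $\pm1$ does not meet the support of $R$. Let $\mu$ be its measure of maximal entropy.

Let $v_1\dots v_n$, with $n\ge3$, be a palindrome such that $v_1=v_n=0$ and all other symbols are $\pm1$. Put $y_v=\iota_{v_1}\cdots\iota_{v_n}(0)$. Then $R(0,y_v)=(y_v,0)$, and
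\[
\beta^k(y_v,0)=\bigl(\iota_{v_{k+1}}\cdots\iota_{v_n}(0),\ \iota_{v_k}\cdots\iota_{v_1}(0)\bigr).
\]
For $0<k<n$ one coordinate has modulus at least $0.5$, so this point is outside the support of $R$. For $k=n$ it equals $(0,y_v)$. Thus $(0,y_v)$ has period $n$ under $f_0$. Near this point $f_0^n$ is affine, and its linear part has trace $0$ and determinant $1$. Hence $f_0^{4n}$ is the identity near $(0,y_v)$.

Choose such palindromes, of increasing lengths $n_j$, so that the $j$th one contains every word of length $j$ in the symbols $\pm1$. Next to the corresponding periodic points, choose small closed discs $D_j$ with $f_0^{4n_j}=\mathrm{id}$ on $D_j$. We can arrange that all the sets $f_0^kD_j$, for $j\ge1$ and $0\le k<4n_j$, are disjoint from each other and from $\Omega$. We can also arrange that every neighbourhood of a point of $\Omega$ contains an iterate of $D_j$ for all large $j$.

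Choose a smooth flow $\Phi_j^t$ and a smooth function $\psi_j$, both supported in the interior of $D_j$, such that $\psi_j$ varies by more than $j$ along some flow line. Define $f=f_0\circ\Phi_j^{\varepsilon_j}$ on $D_j$, and $f=f_0$ off these discs. Put
\[
\phi=\sum_j\bigl(\psi_j\circ\Phi_j^{\varepsilon_j}-\psi_j\bigr).
\]
If $\varepsilon_j>0$ tends to zero fast enough, then $f$ is a $C^\infty$ diffeomorphism and $\phi$ is $C^\infty$. Moreover, $\psi_j$ varies by more than $j$ along some orbit of $\Phi_j^{\varepsilon_j}$. Since $f=\beta$ on $\Omega$, the measure $\mu$ is invariant and ergodic, with entropy $\log2$.

The set $O_j=\bigcup_kf_0^kD_j$ is $f$-invariant. On it, $\phi=u_j\circ f-u_j$, where $u_j=\psi_j\circ f_0^{-k}$ on $f_0^kD_j$. Outside the sets $O_j$ we have $\phi=0$. So $\phi$ has zero sum over every periodic orbit.

Suppose that $u$ is a continuous solution on an invariant open set $U$ with $\mu(U)>0$. Then $U$ contains a compact neighbourhood $N$ of a point of $\Omega$. For all large $j$, some iterate of $D_j$ lies in $N$. The function $u-u_j$ is $f$-invariant on $O_j$, so $u$ varies by more than $j$ on this iterate. Hence $u$ is unbounded on $N$, which is a contradiction. \qed

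\begin{thebibliography}{99}

\bibitem{AKL} A. Avila, A. Kocsard and X.-C. Liu, \emph{Liv\v{s}ic theorem for diffeomorphism cocycles}, Geom. Funct. Anal. 28 (2018).

\bibitem{BaP} L. Backes and M. Poletti, \emph{A Liv\v{s}ic theorem for matrix cocycles over non-uniformly hyperbolic systems}, J. Dynam. Differential Equations 31 (2019).

\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform Hyperbolicity}, Cambridge University Press, 2007.

\bibitem{BLS} E. Bedford, M. Lyubich and J. Smillie, \emph{Polynomial diffeomorphisms of $\mathbb C^2$. IV}, Invent. Math. 112 (1993).

\bibitem{BHN} H. Bruin, M. Holland and M. Nicol, \emph{Liv\v{s}ic regularity for Markov systems}, Ergodic Theory Dynam. Systems 25 (2005).

\bibitem{Bu} C. Butler, \emph{Measurable rigidity of the cohomological equation for linear cocycles over hyperbolic systems}, Israel J. Math. 227 (2018).

\bibitem{BCS} J. Buzzi, S. Crovisier and O. Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. 195 (2022).

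\bibitem{Ch} E. M. Chirka, \emph{Variations of Hartogs' theorem}, Proc. Steklov Inst. Math. 253 (2006).

\bibitem{DKL} J. De Simoi, V. Kaloshin and M. Leguil, \emph{Marked length spectral determination of analytic chaotic billiards with axial symmetries}, Invent. Math. 233 (2023).

\bibitem{GG} G. Ya. Grabarnik and M. Guysinsky, \emph{Liv\v{s}ic theorem for Banach rings}, Discrete Contin. Dyn. Syst. 37 (2017).

\bibitem{JZZ} O. Jenkinson, Y. Zhang and H. Zhao, \emph{The convergence-divergence criterion for the Ma\~n\'e cohomology lemma and Liv\v{s}ic theorem}, arXiv:2610.32484.

\bibitem{JZ} O. Jenkinson and H. Zhao, \emph{Sharpness of the Dini condition in Liv\v{s}ic's theorem and the Ma\~n\'e lemma}, arXiv:2611.38520.

\bibitem{Jo} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem{Kal} B. Kalinin, \emph{Liv\v{s}ic theorem for matrix cocycles}, Ann. of Math. 173 (2011).

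\bibitem{KS} B. Kalinin and V. Sadovskaya, \emph{Periodic data rigidity for cocycles and hyperbolic automorphisms}, arXiv:2604.13401.

\bibitem{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, with a supplement by A. Katok and L. Mendoza, Cambridge University Press, 1995.

\bibitem{KK} A. Katok and A. Kononenko, \emph{Cocycles' stability for partially hyperbolic systems}, Math. Res. Lett. 3 (1996).

\bibitem{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms. I, II}, Ann. of Math. 122 (1985).

\bibitem{L1} A. N. Liv\v{s}ic, \emph{Homology properties of Y-systems}, Math. Notes 10 (1971).

\bibitem{L2} A. N. Liv\v{s}ic, \emph{Cohomology of dynamical systems}, Math. USSR Izv. 6 (1972).

\bibitem{dlL92} R. de la Llave, \emph{Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. 150 (1992).

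\bibitem{dlL97} R. de la Llave, \emph{Analytic regularity of solutions of Livsic's cohomology equation and some applications to analytic conjugacy of hyperbolic dynamical systems}, Ergodic Theory Dynam. Systems 17 (1997).

\bibitem{LMM} R. de la Llave, J. M. Marco and R. Moriy\'on, \emph{Canonical perturbation theory of Anosov systems and regularity results for the Livsic cohomology equation}, Ann. of Math. 123 (1986).

\bibitem{NT} M. Nicol and A. T\"or\"ok, \emph{Whitney regularity for solutions to the coboundary equation on Cantor sets}, Math. Phys. Electron. J. 13 (2007).

\bibitem{Po} M. Pollicott, \emph{Local H\"older regularity of densities and Livsic theorems for non-uniformly hyperbolic diffeomorphisms}, Discrete Contin. Dyn. Syst. 13 (2005).

\bibitem{RRTU} F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi and R. Ures, \emph{Uniqueness of SRB measures for transitive diffeomorphisms on surfaces}, Comm. Math. Phys. 306 (2011).

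\bibitem{Sa} V. Sadovskaya, \emph{Periodic data conjugacy for diffeomorphism cocycles}, arXiv:2610.35460.

\bibitem{Si} J. Siciak, \emph{Separately analytic functions and envelopes of holomorphy of some lower dimensional subsets of $\mathbb C^n$}, Ann. Polon. Math. 22 (1969).

\bibitem{Wi} A. Wilkinson, \emph{The cohomological equation for partially hyperbolic diffeomorphisms}, Ast\'erisque 358 (2013).

\bibitem{ZC0} R. Zou and Y. Cao, \emph{Liv\v{s}ic theorem for matrix cocycles over non-uniformly hyperbolic systems}, Stoch. Dyn. 19 (2019).

\bibitem{ZC} R. Zou and Y. Cao, \emph{Liv\v{s}ic theorems for Banach cocycles: existence and regularity}, arXiv:2004.00928.

\end{thebibliography}

\end{document}
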